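\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ao}{\mathring{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dmu}{\,\mathrm{d}\mu}
\newcommand{\dhmu}{\,\mathrm{d}\hat\mu}
\allowdisplaybreaks

\title{An Alexandrov theorem for surfaces of Willmore type
  in the Schwarzschild manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We consider mean convex critical points of the Willmore functional with fixed area in the spatial Schwarzschild manifold. We show that such a surface is a centered sphere if it encloses the horizon and has non-negative Lagrange parameter. Nothing is assumed about its size, position or shape. Outside twice the Schwarzschild radius, mean convexity alone suffices. In the anti-de Sitter--Schwarzschild manifold, in contrast, uniqueness fails arbitrarily far out, and the foliation by centered spheres does not persist under perturbations of the metric.
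\end{abstract}

\section*{Introduction}
This paper is concerned with the classification of surfaces of Willmore type. These are the surfaces $\Sigma$ in a Riemannian three-manifold $(M,g)$ on which
\begin{equation}
  \label{eq:willmore}
  -\Delta H-H|\Ao|^2-\Rc(\nu,\nu)H=\lambda H
\end{equation}
for some constant $\lambda$. We write $\nu$ for the unit normal, $H$ for the mean curvature, $\Ao$ for the traceless second fundamental form and $\Rc$ for the Ricci curvature of $M$. All surfaces are smooth, closed, connected, two-sided and immersed.

Solutions of~\eqref{eq:willmore} are the critical points, among surfaces of the same area, of the Willmore energy and hence of the Hawking mass,
\begin{equation*}
  \CW(\Sigma)=\frac12\int_\Sigma H^2\dmu,
  \qquad
  m_H(\Sigma)=\frac{|\Sigma|^{1/2}}{(16\pi)^{3/2}}\big(16\pi-2\CW(\Sigma)\big).
\end{equation*}
Lamm, Metzger and Schulze \cite{LMS} proposed them as the surfaces on which the Hawking mass should be evaluated. They singled out the solutions with $H>0$ and $\lambda\geq0$, on which $m_H\geq0$ whenever $M$ has non-negative scalar curvature. Rigidity in this inequality and spacetime versions of it were studied by Pe\~nuela Diaz \cite{PD1,PD2}. The main theorem of \cite{LMS} provides a foliation by such surfaces of every end that is a sufficiently small perturbation of the Schwarzschild manifold
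\begin{equation}
  \label{eq:schwarzschild}
  M=(2m,\infty)\times S^2,\qquad
  g=f^{-2}\,\mathrm{d}r^2+r^2g_{S^2},\qquad
  f=\sqrt{1-2m/r},
\end{equation}
where $m>0$. In~\eqref{eq:schwarzschild} itself the leaves are the centered spheres $S_\rho=\{r=\rho\}$, with $\lambda=2m/\rho^3$.

How canonical these surfaces are depends on their uniqueness. For constant mean curvature the model case was settled by Brendle \cite{Brendle}: the only embedded solutions in~\eqref{eq:schwarzschild} are the $S_\rho$. For equation~\eqref{eq:willmore}, uniqueness was shown in \cite{LMS} among large and almost centered spheres with $H>0$ and $\lambda>0$, and this was improved by Koerber \cite{Koerber}. Eichmair and Koerber \cite{EK} treated large spheres with $m_H\geq0$ whose inner radius is at least a small multiple of the area radius. Eichmair, Koerber, Metzger and Schulze \cite{EKMS} only need the inner radius to dominate the logarithm of the area radius. These results extend to asymptotically Schwarzschild ends, and the later ones do not assume $H>0$. All of them, however, concern large, almost round spheres in the weak field region. Whether Brendle's theorem has a counterpart for~\eqref{eq:willmore} is recorded as an open question in \cite[Remark~2]{EKMS}.

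We prove such a counterpart. Let us say that $\Sigma$ \emph{encloses the horizon} if the projection $\Sigma\to S^2$ has positive degree, where $\Sigma$ is oriented by $\nu$. This holds for every embedded surface which separates the horizon from infinity, with its outward normal.
\begin{maintheorem}
  \label{thm:main}
  Let $\Sigma$ be a surface in the Schwarzschild manifold which encloses the horizon and satisfies~\eqref{eq:willmore} with $H\geq0$ and $\lambda\geq0$. Then $\Sigma$ is a centered sphere.
\end{maintheorem}
The surface may have any area and may come arbitrarily close to the horizon. For star-shaped surfaces the sign of $\lambda$ is automatic, see corollary~\ref{cor:star}. At a definite distance from the horizon we can drop the conditions on both $\lambda$ and the degree.
\begin{maintheorem}
  \label{thm:outer}
  Let $\Sigma$ be a surface of any genus in the region $\{r\geq4m\}$ of the Schwarzschild manifold which satisfies~\eqref{eq:willmore} with $H\geq0$ and some $\lambda\in\mathbb{R}$. Then $\Sigma$ is a centered sphere.
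\end{maintheorem}
We leave open whether there are mean convex solutions which enter $\{r<4m\}$ and either have $\lambda<0$ or fail to enclose the horizon. Surfaces on which $H$ changes sign are not considered here.

Both theorems follow from inequalities which do not involve equation~\eqref{eq:willmore}. Let $c=g(\nu,f\partial_r)$ be the radial component of the normal.
\begin{maintheorem}
  \label{thm:variation}
  Let $\Sigma$ be a surface with $H>0$ in the Schwarzschild manifold which is not a centered sphere.
  \begin{enumerate}
  \item[(i)] If $\Sigma$ encloses the horizon, then the variation with normal speed
    \begin{equation*}
      \frac1H\Big(f^2+\frac mr(1-c)\Big)-\frac{frc}{2}
    \end{equation*}
    satisfies $\delta|\Sigma|>0$ and $\delta\CW<0$.
  \item[(ii)] If $\Sigma\subset\{r\geq4m\}$, then the variation with normal speed $f/H-rc/2$ satisfies $\delta|\Sigma|=0$ and $\delta\CW<0$.
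  \end{enumerate}
\end{maintheorem}
The speed in (ii) is that of the locally constrained inverse mean curvature flow of Brendle, Guan and Li, see \cite{SX,Scheuer}. Thus the Hawking mass increases along this flow in $\{r\geq4m\}$.

Brendle's theorem also holds in the anti-de Sitter--Schwarzschild manifold, which is given by the metric in~\eqref{eq:schwarzschild} with $f^2=1+r^2-2m/r$. Moreover, it was expected in \cite{LMS} that the results there carry over to asymptotically hyperbolic ends. Equation~\eqref{eq:willmore} turns out to behave differently in this setting.
\begin{maintheorem}
  \label{thm:ads}
  Let $g$ be the anti-de Sitter--Schwarzschild metric of mass $m>0$. There are radii $\rho_1<\rho_2<\cdots$ with $\rho_l\to\infty$ such that the following holds.
  \begin{enumerate}
  \item[(i)] Each $S_{\rho_l}$ is the $C^4$-limit of embedded, star-shaped solutions of~\eqref{eq:willmore} with $H>0$ and $\lambda>2$ which are not centered spheres.
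  \item[(ii)] Let $l$ be odd. There is a smooth function $\zeta$, supported in any given neighborhood of $S_{\rho_l}$, with the following property. If $\delta>0$ is small, and $\eps\neq0$ is small depending on $\delta$, then the metric $e^{2\eps\zeta}g$ admits no family of pairwise disjoint surfaces of Willmore type
    \begin{equation*}
      \{r=\rho_l+t+u_t\},\qquad |t|\leq\delta,
    \end{equation*}
    with $\int_{S^2}u_t=0$ and $\|u_t\|_{C^{4,1/2}(S^2)}\leq\delta$.
  \end{enumerate}
\end{maintheorem}
Here $\lambda>2$ is the hyperbolic form of the condition $\lambda>0$. Superposing the perturbations in (ii) gives metrics which approach $g$ as fast as one likes, and for which the foliation by centered spheres has no nearby continuation across infinitely many radii. A related phenomenon is due to Neves \cite{Neves}, who found that large non-round spheres in this manifold can have hyperbolic Hawking mass greater than $m$.

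The paper is organized as follows. In section~\ref{sec:prelim} we rewrite the geometry of $\Sigma$ in terms of a cylinder conformal to~\eqref{eq:schwarzschild}. In section~\ref{sec:variation} we express the variations in theorem~\ref{thm:variation} as integrals of quadratic polynomials in $\nabla\log H$ and $\Ao$.

These polynomials have no sign. In the spirit of Robinson's proof of static uniqueness \cite{Robinson}, we add terms of known integral which make them non-negative at every point. For part (i) this is done in section~\ref{sec:enclosing}, where the key term comes from a Gauss--Bonnet inequality for the part of $\Sigma$ that faces the horizon. Part (ii) is treated in section~\ref{sec:outer} by means of the Codazzi equation.

Theorems~\ref{thm:main} and~\ref{thm:outer} are deduced in section~\ref{sec:uniqueness}. Finally, in section~\ref{sec:ads} we compute the linearized operator in the hyperbolic case and prove theorem~\ref{thm:ads}.

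\section{Preliminaries}
\label{sec:prelim}
\subsection{The conformal cylinder}
Until section~\ref{sec:ads}, $(M,g)$ is the manifold~\eqref{eq:schwarzschild}. We set $y=m/r$, so that
\begin{equation*}
  f^2+2y=1,\qquad 0<y<\tfrac12.
\end{equation*}
Define $\tau$ by $\mathrm{d}\tau=\mathrm{d}r/(rf)$. Then $g=r^2\hat g$ with the product metric $\hat g=\mathrm{d}\tau^2+g_{S^2}$, and
\begin{equation}
  \label{eq:radial}
  \partial_\tau r=fr,\qquad\partial_\tau f=y,\qquad\partial_\tau y=-fy.
\end{equation}
From now on $\nabla$, $\dv$, $\la\cdot,\cdot\ra$, $|\cdot|$ and $\mathrm{d}\hat\mu$ refer to the metric $\hat\gamma$ that $\hat g$ induces on $\Sigma$. The quantities $H$, $|\Ao|$, $\Rc(\nu,\nu)$ and the area $|\Sigma|$ are still computed with respect to $g$.

\subsection{Geometric equations}
The $\hat g$-unit normal is $\hat\nu=r\nu$, and $c=\hat g(\hat\nu,\partial_\tau)$. We put
\begin{equation*}
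  T=\nabla\tau=\partial_\tau-c\hat\nu,\qquad t=|T|^2=1-c^2.
\end{equation*}
Thus $\Sigma$ is a centered sphere if and only if $t\equiv0$. We write the second fundamental form with respect to $\hat g$ as $S+e\hat\gamma$, where $S$ is traceless with eigenvalues $\pm\alpha$, $\alpha\geq0$. Then $|S|^2=2\alpha^2$, and $|SX|=\alpha|X|$ for every tangent vector $X$. In particular,
\begin{equation*}
  S(T,T)=\hat\alpha t\qquad\text{for some}\quad|\hat\alpha|\leq\alpha.
\end{equation*}
Since $\partial_\tau$ is parallel,
\begin{equation}
  \label{eq:T}
  \nabla c=ST+eT,\qquad\nabla_XT=-c(SX+eX),\qquad\dv T=-2ce.
\end{equation}
The Ricci tensor of $\hat g$ is $\hat g-\mathrm{d}\tau^2$. Hence the Codazzi and Gauss equations are
\begin{equation}
  \label{eq:GC}
  \dv S=\nabla e-cT,\qquad K=c^2+e^2-\alpha^2,
\end{equation}
where $K$ is the Gauss curvature of $\hat\gamma$. The terms in~\eqref{eq:willmore} are given by
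\begin{equation}
  \label{eq:conformal}
  \eta:=\tfrac12rH=e+fc,\qquad r^2|\Ao|^2=|S|^2,\qquad r^2\Rc(\nu,\nu)=y(1-3c^2).
\end{equation}
Up to the end of section~\ref{sec:outer} we assume $H>0$ and write $h=\log H$, so that
\begin{equation}
  \label{eq:eta}
  \nabla\eta=\eta(\nabla h+fT).
\end{equation}
\begin{lemma}
  \label{lem:codazzi}
  We have
  \begin{equation*}
    \dv(ST)=\eta\la\nabla h,T\ra-fS(T,T)-3yct-c|S|^2.
  \end{equation*}
\end{lemma}
\begin{proof}
  Differentiating $e=\eta-fc$ gives $\nabla e=\eta\nabla h-fST+(f^2-y)cT$. As $f^2-y-1=-3y$, the Codazzi equation becomes $\dv S=\eta\nabla h-fST-3ycT$. The claim follows from~\eqref{eq:T}.
\end{proof}

\section{First variation}
\label{sec:variation}
Define the function
\begin{equation}
  \label{eq:w}
  w=-\dv\nabla h-|\nabla h|^2-|S|^2-y(1-3c^2).
\end{equation}
By~\eqref{eq:conformal}, the left hand side of~\eqref{eq:willmore} equals $r^{-2}Hw$. This left hand side is the $L^2$-gradient of $\CW$, see \cite[Section 2]{LMS}. A variation with normal speed $\psi/H$ therefore satisfies
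\begin{equation}
  \label{eq:first-variation}
  \delta\CW=\int_\Sigma\psi w\dhmu,\qquad\delta|\Sigma|=\int_\Sigma r^2\psi\dhmu,
\end{equation}
and equation~\eqref{eq:willmore} says that $w=\lambda r^2$.

Our computations rest on the vector field
\begin{equation*}
  V=c\nabla h-ST.
\end{equation*}
In Euclidean space $\eta V$ is, up to a factor, the conserved current that belongs to the scaling invariance of $\CW$, cf.\ \cite{Riviere,Bernard}. The mass contributes a simple source term to this conservation law.
\begin{lemma}
  \label{lem:V}
  We have
  \begin{equation*}
    \dv V=-\la V,\nabla h+fT\ra+c(2y-w)
    \qquad\text{and}\qquad
    \dv(\eta V)=c\eta(2y-w).
  \end{equation*}
\end{lemma}
\begin{proof}
  By~\eqref{eq:T} and~\eqref{eq:w},
  \begin{equation*}
    \dv(c\nabla h)=S(T,\nabla h)+e\la\nabla h,T\ra-c\big(|\nabla h|^2+|S|^2+y(1-3c^2)+w\big).
  \end{equation*}
  Subtracting the formula of lemma~\ref{lem:codazzi} gives the first identity. The second one then follows from~\eqref{eq:eta}.
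\end{proof}
The two speeds in theorem~\ref{thm:variation} are $\psi_1/H$ and $\psi_2/H$, where
\begin{equation*}
  \psi_1=f^2+y(1-c)-fc\eta=1-y-c(f\eta+y),\qquad\psi_2=f-c\eta.
\end{equation*}
We denote the corresponding variations by $\delta_1$ and $\delta_2$.
\begin{proposition}
  \label{prop:variation}
  On every surface with $H>0$,
  \begin{equation*}
    \delta_1|\Sigma|=\frac12\int_\Sigma r^2y(1-c)^2\dhmu,\qquad
    \delta_2|\Sigma|=0,\qquad
    \delta_i\CW=-\int_\Sigma Q_i\dhmu,
  \end{equation*}
  where
  \begin{align*}
    Q_1&=(1-y-yc)|\nabla h|^2+yS(T,\nabla h)+(1-y)|S|^2\\
    &\quad+y(\eta-2f)\la V,T\ra-fy\la\nabla h,T\ra+2y^2(1-c)(1+2c),\\
    Q_2&=f|\nabla h|^2+f|S|^2-y\la\nabla h,T\ra.
  \end{align*}
\end{proposition}
\begin{proof}
  The formulas for the area follow from~\eqref{eq:first-variation} and
  \begin{equation}
    \label{eq:minkowski}
    \dv(r^2T)=2r^2(f-c\eta),\qquad\dv(fr^2T)=r^2(yt+2f^2-2fc\eta).
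  \end{equation}
  From~\eqref{eq:radial}, \eqref{eq:w} and lemma~\ref{lem:V} we get
  \begin{align*}
    \dv\big((y-1)\nabla h\big)
    &=(1-y)\big(|\nabla h|^2+|S|^2+y(1-3c^2)+w\big)-fy\la\nabla h,T\ra,\\
    \dv\big((f\eta+y)V\big)
    &=y(\eta-2f)\la V,T\ra-y\la V,\nabla h\ra+c(f\eta+y)(2y-w),\\
    \dv(fyT)&=y^2t-f^2y(1-3c^2)-2fyc\eta.
  \end{align*}
  Since $1-y=f^2+y$, these three lines add up to $Q_1+\psi_1w$. In the same way, using $\dv(yT)=-fy(1-3c^2)-2yc\eta$, we find
  \begin{equation*}
    \dv(-f\nabla h+\eta V+yT)=Q_2+\psi_2w.
  \end{equation*}
  Now integrate both identities.
\end{proof}

\section{Integral curvature estimates around the horizon}
\label{sec:enclosing}
In this section we prove part (i) of theorem~\ref{thm:variation}.

\subsection{The inward facing part}
The following lemma is the only place where the degree of the projection $\Sigma\to S^2$ is used. We denote this degree by $\deg\Sigma$. Let $\sgn c=1$ for $c\geq0$ and $\sgn c=-1$ for $c<0$.
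\begin{lemma}
  \label{lem:GB}
  The Lipschitz vector field $U=(ST-eT)/(1+|c|)$ satisfies
  \begin{equation}
    \label{eq:U}
    \dv U=(\sgn c)(e^2-\alpha^2)-c(1-|c|)
  \end{equation}
  almost everywhere. If $\Sigma$ encloses the horizon, then $\int_{\{c<0\}}K\dhmu\leq0$.
\end{lemma}
\begin{proof}
  Equations~\eqref{eq:T} and~\eqref{eq:GC} give
  \begin{equation*}
    \dv(ST-eT)=2c(e^2-\alpha^2)-ct,\qquad\la\nabla c,ST-eT\ra=(\alpha^2-e^2)t.
  \end{equation*}
  As $\nabla|c|=(\sgn c)\nabla c$ almost everywhere, \eqref{eq:U} follows. By the Gauss equation it can be written as $\dv U=(\sgn c)K-c$. The Jacobian of the projection to $S^2$ is $c$, so that
  \begin{equation*}
    \int_\Sigma(\sgn c)K\dhmu=\int_\Sigma c\dhmu=4\pi\deg\Sigma.
  \end{equation*}
  Subtracting this from the Gauss--Bonnet formula, we obtain
  \begin{equation*}
    2\int_{\{c<0\}}K\dhmu=2\pi\chi(\Sigma)-4\pi\deg\Sigma\leq0.\qedhere
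  \end{equation*}
\end{proof}
We introduce the weights
\begin{equation*}
  q=y^2(1+2y),\qquad n=2+6y.
\end{equation*}
They satisfy $\partial_\tau q=-nfy^2$, as well as $y^2\leq q\leq y$ and $ny\leq\frac52$. Set
\begin{equation}
  \label{eq:Q}
  \begin{split}
    Q&=Q_1+q\big((\sgn c)(e^2-\alpha^2)-c(1-|c|)\big)+nfy^2(1-|c|)(e-\hat\alpha)\\
    &\quad+\mathbf{1}_{\{c<0\}}(c^2+e^2-\alpha^2).
  \end{split}
\end{equation}
Then $Q=Q_1+\dv(qU)+\mathbf{1}_{\{c<0\}}K$ almost everywhere. If $\Sigma$ encloses the horizon, proposition~\ref{prop:variation} and lemma~\ref{lem:GB} give
\begin{equation*}
  \delta_1\CW\leq-\int_\Sigma Q\dhmu.
\end{equation*}
Moreover $\delta_1|\Sigma|>0$ unless $t\equiv0$. Part (i) of theorem~\ref{thm:variation} is thus a consequence of the next statement.
\begin{proposition}
  \label{prop:Q}
  We have $Q\geq0$ on $\Sigma$, and $Q>0$ wherever $t>0$.
\end{proposition}
The proof is algebraic and occupies the next two subsections.

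\subsection{The estimate for $c\geq0$}
We split $Q$ according to $1=2y+f^2$, into one part that dominates at the horizon and one that dominates at infinity. With $z=2ye$ let
\begin{equation*}
  Q'=y\big((1-c)|\nabla h|^2+S(T,\nabla h)+\alpha^2+z\la V,T\ra+z^2\big),\qquad Q''=Q-Q'.
\end{equation*}
\begin{lemma}
  We have $Q'\geq0$.
\end{lemma}
\begin{proof}
  This is clear if $T=0$. Otherwise we use $\la V,T\ra=c\la\nabla h,T\ra-\hat\alpha t$ and minimize over $\nabla h$:
  \begin{align*}
    \frac{4Q'}{y}
    &\geq4(\alpha^2-z\hat\alpha t+z^2)-\frac{|ST+czT|^2}{1-c}\\
    &=(3-c)\alpha^2-2(1+c)(2-c)\hat\alpha z+(4-c^2-c^3)z^2.
  \end{align*}
  This is non-negative, because $|\hat\alpha|\leq\alpha$ and
  \begin{equation*}
    (3-c)(4-c^2-c^3)-(1+c)^2(2-c)^2=8(1-c)\geq0.\qedhere
  \end{equation*}
\end{proof}
\begin{lemma}
  If $0\leq c\leq1$ then $Q''\geq0$, with strict inequality for $c<1$.
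\end{lemma}
\begin{proof}
  Put $x=fe$ and
  \begin{equation*}
    P=1+2c-c^2-cx,\qquad\Lambda=\Lambda_0-tx,\qquad\Lambda_0=t(2-c)-ny(1-c).
  \end{equation*}
  We have $\eta-2f-z=f(x+c-2)$ and $q-4y^3=f^2y^2$. Hence
  \begin{align*}
    Q''&=f^2|\nabla h|^2-fyP\la\nabla h,T\ra+(2f^2+y-q)\alpha^2+fy\Lambda\hat\alpha\\
    &\quad+y^2\big(x^2+n(1-c)x+(1-c)(2+2c+f^2c)\big).
  \end{align*}
  Since $q\leq y$, completing the squares gives
  \begin{equation}
    \label{eq:Q2}
    y^{-2}Q''\geq x^2+n(1-c)x+(1-c)(2+2c+f^2c)-\tfrac14tP^2-\tfrac18\Lambda^2.
  \end{equation}
  Note that $1\leq1+2c-c^2\leq2$. From $(1+c)(2-c)\geq2$ and $ny\leq\frac52$ we also get
  \begin{equation}
    \label{eq:L0}
    -\tfrac12(1-c)\leq\Lambda_0\leq t(2-c).
  \end{equation}

  Suppose first that $x\geq0$. Then $P^2\leq4+c^2x^2$ and $\Lambda^2\leq4t^2+(1-c)x+t^2x^2$. As $\frac14tc^2+\frac18t^2\leq\frac18$, estimate~\eqref{eq:Q2} yields
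  \begin{equation*}
    y^{-2}Q''\geq\tfrac78x^2+\tfrac{15}{8}(1-c)x+t-\tfrac12t^2\geq\tfrac12t.
  \end{equation*}

  Now suppose that $\xi=-x>0$. Since $\eta>0$ we have $\xi=f^2c-f\eta\leq f^2c$. Consequently $6y\xi\leq6yf^2c\leq\frac34c$, and the first three terms on the right of~\eqref{eq:Q2} add up to at least
  \begin{equation*}
    \xi^2-(1-c)\xi+(1-c)\big(2+\tfrac54c\big).
  \end{equation*}
  Furthermore $|P|\leq2+c\xi$, and $|\Lambda|\leq2t$ by~\eqref{eq:L0} and $\xi\leq c$. With $tc^2\leq\frac14$ we arrive at
  \begin{align*}
    y^{-2}Q''
    &\geq\tfrac{15}{16}\xi^2-(1-c^3)\xi+(1-c)\big(1+\tfrac14c\big)-\tfrac12t^2\\
    &\geq-\tfrac4{15}(1-c^3)^2+(1-c)\big(1+\tfrac14c\big)-\tfrac12t^2\\
    &=\tfrac1{60}(1-c)\big(14(1-c)^2-3c+46c^3+16c^4+16c^5\big).
  \end{align*}
  The last factor is positive, as $14(1-c)^2>3c$ for $c\leq\frac13$ and $46c^3>3c$ for $c\geq\frac13$.
\end{proof}

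\subsection{The estimate for $c<0$}
The following lemma completes the proof of proposition~\ref{prop:Q}.
\begin{lemma}
  If $c<0$ then $Q\geq\frac12y^2(1+c)$.
\end{lemma}
\begin{proof}
  Let $b=-c\in(0,1]$. Now $e=\eta+fb\geq\eta>0$, and~\eqref{eq:Q} reads
  \begin{align*}
    Q&=(1-y+yb)|\nabla h|^2+yS(T,\nabla h)+(f^2+q)\alpha^2-yP\la\nabla h,T\ra+y\Lambda\hat\alpha\\
    &\quad+(1-q)e^2+nfy^2(1-b)e+2y^2(1+b)(1-2b)+qb(1-b)+b^2,
  \end{align*}
  where this time
  \begin{equation*}
    P=b\eta+f(1-2b),\qquad\Lambda=f(1-b)(2+2b-ny)-t\eta.
  \end{equation*}
  As $y^2\leq q\leq\frac12$ and $4y^2\leq1$, the second line of $Q$ is at least
  \begin{equation}
    \label{eq:gain}
    y^2\big(2\eta^2+2(1-b)f\eta+(1-b)(2+b)\big).
  \end{equation}
  In the first line we use $y|S(T,\nabla h)|\leq\frac14|\nabla h|^2+y^2\alpha^2$. The remaining coefficients of $|\nabla h|^2$ and $\alpha^2$ satisfy
  \begin{equation*}
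    A=\tfrac34-y+yb\geq\max\{\tfrac14,\tfrac12f^2\},\qquad
    B=f^2+2y^3\geq\max\{\tfrac14,f^2\}.
  \end{equation*}
  The first line is therefore at least $-y^2\big(tP^2/(4A)+\Lambda^2/(4B)\big)$. Using $2b(1-2b)\leq\frac14$ and $-\frac12\leq2+2b-ny\leq2+2b$, we estimate
  \begin{align*}
    \frac{tP^2}{4A}&\leq tb^2\eta^2+\tfrac12(1-b)f\eta+\tfrac12t(1-2b)^2,\\
    \frac{\Lambda^2}{4B}&\leq t^2\eta^2+(1-b)f\eta+t^2.
  \end{align*}
  Here $tb^2+t^2=t\leq1$ and
  \begin{equation*}
    \tfrac12t(1-2b)^2+t^2=(1-b)\big(\tfrac32-\tfrac12b-b^2+b^3\big)\leq\tfrac32(1-b).
  \end{equation*}
  Comparison with~\eqref{eq:gain} gives the claim.
\end{proof}

\section{Integral curvature estimates in $\{r\geq4m\}$}
\label{sec:outer}
Here we prove part (ii) of theorem~\ref{thm:variation}. No topological information is available, so only a divergence may be added to $Q_2$. We use the rescaled quantities
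\begin{equation*}
  z=\frac yf,\qquad\eps=\frac y{f^2},\qquad\sigma=\frac\eta f,\qquad
  p=\frac{\nabla h}{z},\qquad s=\frac Sz,\qquad\beta=\frac\alpha z.
\end{equation*}
The condition $r\geq4m$ means that $\eps\leq\frac12$. We also abbreviate
\begin{equation*}
  a=\sigma-c,\qquad d=\sigma-2c,\qquad N=\sigma d+4=a^2+3+t,\qquad k=\frac{\sigma(4-d^2)}{N^2},
\end{equation*}
and consider the smooth vector field
\begin{equation*}
  Z=\frac{zd}{N}\,ST-\frac{3z^2t}{4N}\,T.
\end{equation*}
\begin{lemma}
  \label{lem:Z}
  We have $Q_2+\dv Z=fz^2R_\eps$, where
  \begin{equation*}
    R_\eps=|p|^2+B\beta^2+\eps k\,s(T,p)-\frac{2P}{N}\la p,T\ra-\frac\Lambda N s(T,T)+\frac{t}{N^2}(G+P^2)
  \end{equation*}
  and
  \begin{align*}
    B&=2-\eps\Big(\frac{2cd}{N}+\frac{8t}{N^2}\Big),&
    P&=2-\frac{3\eps t\sigma a}{4N},\\
    \Lambda&=3d+\eps\Big(\frac{8a}{N}-\frac{3c}{2}+\frac{3t\sigma}{2N}\Big),&
    G&=\tfrac32(1+c^2)N+\tfrac32\eps t(4-c\sigma)-P^2.
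  \end{align*}
\end{lemma}
\begin{proof}
  The formulas of section~\ref{sec:prelim} take the form
  \begin{gather*}
    \nabla z=-fz(1+\eps)T,\qquad
    \nabla\sigma=f\sigma\big(T+\eps(p-T)\big),\qquad
    \nabla c=f(aT+\eps sT),\\
    \dv T=-2fca,\qquad
    \dv(ST)=fz\big(\sigma\la p,T\ra-s(T,T)-3ct-2\eps c\beta^2\big).
  \end{gather*}
  With $\sigma+d=2a$ they imply
  \begin{align*}
    \nabla N&=2f\eps\sigma\big(a(p-T)-sT\big),\\
    \nabla\frac dN&=f\Big(-\frac dNT+\eps k(p-T)-\frac{8\eps}{N^2}sT\Big).
  \end{align*}
  Using $d/N+k=8a/N^2$ and $N-\sigma a=4-c\sigma$, we compute
  \begin{align*}
    \frac{1}{fz^2}\dv\Big(\frac{zd}{N}ST\Big)
    &=\Big(1-\frac4N\Big)\la p,T\ra-\frac{3d}{N}\big(s(T,T)+ct\big)\\
    &\quad+\eps\Big(k\,s(T,p)-\frac{8a}{N^2}s(T,T)-\Big(\frac{2cd}{N}+\frac{8t}{N^2}\Big)\beta^2\Big),\\
    -\frac{1}{fz^2}\dv\Big(\frac{3z^2t}{4N}T\Big)
    &=\frac{3t}{2N}(t+2ca)+\frac{3\eps}{2N}\Big(c-\frac{t\sigma}{N}\Big)s(T,T)\\
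    &\quad+\frac{3\eps t}{2N^2}\big(\sigma a\la p,T\ra+t(4-c\sigma)\big).
  \end{align*}
  It remains to add $Q_2/(fz^2)=|p|^2+2\beta^2-\la p,T\ra$.
\end{proof}
\begin{lemma}
  \label{lem:bounds}
  The following inequalities hold:
  \begin{equation*}
    \frac{|a|\sqrt t}{N}\leq\frac14,\qquad
    \frac{\sigma\sqrt t}{N}\leq\frac1{2\sqrt3},\qquad
    |k|\leq\frac{4\sigma}{3N},\qquad
    \frac{2cd}{N}+\frac{8t}{N^2}\leq\frac12.
  \end{equation*}
\end{lemma}
\begin{proof}
  The first follows from $N\geq a^2+4t$. For the second we use $N=\sigma^2-2c\sigma+4\geq2(2-c)\sigma$ and $(2-c)^2\geq3t$. For the third, note that $N\geq3$ and $N=d^2+2cd+4\geq\frac34d^2$.

  If $cd\leq0$, the last inequality follows from $N^2\geq(3+t)^2\geq16t$. If $cd>0$, then $N>4$ and the left hand side is at most $(2cd+2t)/N$. This is at most $\frac12$, since $N-4cd-4t=d^2-2cd+4c^2\geq0$.
\end{proof}
\begin{proposition}
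  \label{prop:R}
  If $0\leq\eps\leq\frac12$, then $R_\eps\geq0$, and $R_\eps>0$ wherever $t>0$.
\end{proposition}
\begin{proof}
  For fixed $\sigma$, $c$, $T$, $p$ and $s$, the expression $R_\eps$ is affine in $\eps$. So it suffices to consider $\eps=0$ and $\eps=\frac12$. Minimizing over $p$ gives
  \begin{equation*}
    R_\eps\geq B'\beta^2-\frac{|\Lambda'|t}{N}\beta+\frac{tG}{N^2},
    \qquad B'=B-\tfrac14\eps^2k^2t,\qquad\Lambda'=\Lambda-\eps kP.
  \end{equation*}
  We have to show that $B'>0$ and $t\Lambda'^2<4B'G$. Inserting $d=a-c$ and $\sigma=a+c$, and then minimizing over $ca$, we find
  \begin{equation}
    \label{eq:G}
    \begin{split}
      G-\tfrac32td^2
      &=3(ca)^2+\big(3-\tfrac32\eps\big)t\,ca+6+3c^2+\tfrac32\eps t(4-c^2)-P^2\\
      &\geq6+3c^2+\tfrac32\eps t(4-c^2)-\tfrac1{12}\big(3-\tfrac32\eps\big)^2-P^2.
    \end{split}
  \end{equation}

  For $\eps=0$ this gives $4B'G\geq12td^2+10>9td^2=t\Lambda'^2$.

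  Let $\eps=\frac12$. As $-\frac14c^2\leq\sigma a\leq2N$, we have $-\frac1{48}\leq t\sigma a/N\leq2$, and hence $0<P\leq2+\frac1{128}$. Estimate~\eqref{eq:G} becomes
  \begin{equation*}
    G-\tfrac32td^2\geq9-\tfrac34tc^2-\tfrac{27}{64}-P^2\geq4.3.
  \end{equation*}
  By lemma~\ref{lem:bounds} we have $k^2t\leq\frac4{27}$ and $4B'\geq7-\frac1{27}>6.96$. The same lemma gives
  \begin{equation*}
    \sqrt t\,|\Lambda'-3d|
    \leq\frac12\Big(2+\frac34+\Big(\frac32+\frac43P\Big)\frac1{2\sqrt3}\Big)\leq2.
  \end{equation*}
  The Cauchy--Schwarz inequality now yields
  \begin{equation*}
    t\Lambda'^2\leq\big(3\sqrt t\,|d|+2\big)^2
    \leq\Big(6+\frac4{4.3}\Big)\big(\tfrac32td^2+4.3\big)\leq6.94\,G<4B'G.\qedhere
  \end{equation*}
\end{proof}
By proposition~\ref{prop:variation} and lemma~\ref{lem:Z} we have $\delta_2|\Sigma|=0$ and $\delta_2\CW=-\int_\Sigma fz^2R_\eps\dhmu$. Thus proposition~\ref{prop:R} completes the proof of theorem~\ref{thm:variation}.

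\section{Uniqueness in Schwarzschild}
\label{sec:uniqueness}
\begin{lemma}
  \label{lem:positive}
  A solution of~\eqref{eq:willmore} with $H\geq0$ satisfies $H>0$.
\end{lemma}
\begin{proof}
  At a maximum of $r$ on $\Sigma$ we have $|H|\geq2f/r>0$. We regard~\eqref{eq:willmore} as a linear equation for $H$ and apply the strong maximum principle.
\end{proof}
\begin{proof}[Proof of theorems~\ref{thm:main} and~\ref{thm:outer}]
  By lemma~\ref{lem:positive} we have $H>0$. On a solution of~\eqref{eq:willmore} every variation satisfies $\delta\CW=\lambda\,\delta|\Sigma|$. Suppose that $\Sigma$ is not a centered sphere. In the situation of theorem~\ref{thm:main}, part (i) of theorem~\ref{thm:variation} gives $0>\delta_1\CW=\lambda\,\delta_1|\Sigma|\geq0$. In the situation of theorem~\ref{thm:outer}, part (ii) gives $0>\delta_2\CW=0$. Both are impossible.
\end{proof}
\begin{corollary}
  \label{cor:star}
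  Let $\Sigma$ be a solution of~\eqref{eq:willmore} in the Schwarzschild manifold, for any $\lambda\in\mathbb{R}$. If $H\geq0$ and $\Sigma$ is star-shaped in the sense that $c\geq0$, then $\Sigma$ is a centered sphere.
\end{corollary}
\begin{proof}
  At a maximum of $r$ we have $c=1$, so that $4\pi\deg\Sigma=\int_\Sigma c\dhmu>0$. We integrate~\eqref{eq:minkowski} and the second identity of lemma~\ref{lem:V}, with $w=\lambda r^2$. This gives
  \begin{equation*}
    \lambda\int_\Sigma r^2f\dhmu=\lambda\int_\Sigma r^2c\eta\dhmu=2\int_\Sigma yc\eta\dhmu>0.
  \end{equation*}
  Hence $\lambda>0$ and theorem~\ref{thm:main} applies.
\end{proof}

\section{The linearized operator in the hyperbolic case}
\label{sec:ads}
In this last section $f^2=1+r^2-2m/r$, all geometric quantities refer to the ambient metric itself, and $t$ and $\eps$ denote real parameters.

\subsection{Eigenvalues}
The sphere $S_\rho$ is umbilical, with $H=2f/\rho$ and $\Rc(\nu,\nu)=-2-2m/\rho^3$. Hence it solves~\eqref{eq:willmore} with $\lambda=2+2m/\rho^3$. For a function $u$ on $S^2$ of mean zero, we evaluate
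\begin{equation*}
  H^{-1}\Delta H+|\Ao|^2+\Rc(\nu,\nu)
\end{equation*}
on the graph $\{r=\rho+u\}$, subtract its mean over $S^2$, and call the result $\CF(\rho,u)$. For small $u$ this is a smooth map from the functions of mean zero in $C^{4,1/2}(S^2)$ to those in $C^{0,1/2}(S^2)$. Its zeros are the graphs of Willmore type, and $\CF(\rho,0)=0$. Let $E_l$ be the space of spherical harmonics of degree $l\geq1$, and let $\mu_l=l(l+1)$.
\begin{lemma}
  \label{lem:eigen}
  The elliptic operator $D_u\CF(\rho,0)$ acts on $E_l$ as multiplication by $-D_l(\rho)/(2f^2\rho^3)$, where
  \begin{equation*}
    D_l(\rho)=(\mu_l-2)\Big(\mu_l+\frac{6m}{\rho}\Big)+\frac{24m^2}{\rho^2}-12m\rho.
  \end{equation*}
  Each $D_l$ has exactly one positive zero $\rho_l$, and $D_l'(\rho_l)<0$. The $\rho_l$ lie outside the horizon, are strictly increasing, and tend to infinity.
\end{lemma}
\begin{proof}
  A function $u\in E_l$ corresponds to the normal speed $u/f$. The Jacobi operator gives
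  \begin{equation*}
    \delta H=\Big(\frac{\mu_l}{\rho^2}-\frac{2f^2}{\rho^2}+2+\frac{2m}{\rho^3}\Big)\frac uf
    =\Big(\mu_l-2+\frac{6m}{\rho}\Big)\frac{u}{f\rho^2}.
  \end{equation*}
  We have $\delta|\Ao|^2=0$. Since $\nu$ is an eigenvector of $\Rc$, we also have $\delta\big(\Rc(\nu,\nu)\big)=6mu/\rho^4$. Therefore
  \begin{equation*}
    -2f^2\rho^3D_u\CF(\rho,0)u
    =\Big(\mu_l\Big(\mu_l-2+\frac{6m}{\rho}\Big)-\frac{12mf^2}{\rho}\Big)u=D_l(\rho)u.
  \end{equation*}
  On $(0,\infty)$ the function $D_l$ decreases from $+\infty$ to $-\infty$ with negative derivative. For fixed $\rho$ it increases strictly to infinity with $l$. Finally $\rho_1^3=2m$, so that $f(\rho_1)=1$.
\end{proof}
For the Schwarzschild metric the term $-12m\rho$ is absent, and every $D_l$ is positive. The related second variation of the Hawking mass in the de Sitter--Schwarzschild case was computed by M\'aximo and Nunes \cite{MN}.

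\subsection{Failure of uniqueness and of persistence}
\begin{proof}[Proof of theorem~\ref{thm:ads}]
  (i) We restrict $\CF$ to functions that are invariant under the rotations about an axis. By lemma~\ref{lem:eigen}, the kernel of $D_u\CF(\rho_l,0)$ is spanned by the zonal harmonic $Y\in E_l$, and the range is the $L^2$-orthogonal complement of $Y$. Moreover, $\partial_\rho D_u\CF(\rho_l,0)Y$ is a nonzero multiple of $Y$, so it does not lie in the range. These are the hypotheses of the theorem of Crandall and Rabinowitz \cite[Theorem 1.7]{CR}. It provides a continuous curve of zeros $(\rho(s),sY+o(s))$ of $\CF$ with $\rho(0)=\rho_l$. For small $s\neq0$ the corresponding graphs have the stated properties.

  (ii) Choose $\zeta$ equal to $(r-\rho_l)^2Y$ near $S_{\rho_l}$, and define $\CF_\eps$ as above with respect to $e^{2\eps\zeta}g$. On $S_{\rho_l}$ both $\zeta$ and $\mathrm{d}\zeta$ vanish. Thus only the Ricci curvature changes there, and
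  \begin{equation*}
    \CF_\eps(\rho_l,0)=-4\eps f(\rho_l)^2Y.
  \end{equation*}
  Write $\rho=\rho_l+t$, and let $v$ be the $L^2$-projection of $u$ to $E_l$. By the implicit function theorem, the component of the equation $\CF_\eps(\rho,u)=0$ orthogonal to $E_l$ determines a small solution $u$ as a smooth function of $(t,v,\eps)$, with $\|u\|_{C^{4,1/2}}\leq C(|v|+|\eps|)$. What remains is an equation $\Phi(t,v,\eps)=0$ in $E_l$.

  The antipodal map is an isometry of $g$. It acts on $E_l$ as $-1$, because $l$ is odd. Hence $\Phi(t,\cdot,0)$ is odd, and lemma~\ref{lem:eigen} gives
  \begin{equation*}
    \Phi=c_0tv-4\eps f(\rho_l)^2Y+O\big(t^2|v|+|v|^3+|\eps|(|t|+|v|+|\eps|)\big)
  \end{equation*}
  with $c_0\neq0$.

  Suppose that a family $u_t$ as in the theorem exists, and let $v_t$ be its projection to $E_l$. For small $\delta$ and $\eps$ the expansion implies
  \begin{equation}
    \label{eq:reduced}
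    |t||v_t|\leq C_1\big(|v_t|^3+|\eps|\big)\qquad\text{and}\qquad|\eps|\leq C_1|v_0|^3.
  \end{equation}
  Here and below the constants depend on neither $\delta$ nor $\eps$. Put
  \begin{equation*}
    \Theta=\sup_{|t|\leq\delta}|v_t|\leq C\delta,\qquad t_*=2C_1\Theta^2+|\eps|^{1/2}.
  \end{equation*}
  If $\delta$ is small, and $\eps$ is small depending on $\delta$, then $t_*\leq\delta$. For $|t|\geq t_*$, the first inequality in~\eqref{eq:reduced} yields $|v_t|\leq C_1|\eps|^{1/2}$. Disjoint graphs over $S^2$ are ordered in the same way as their mean values. For $|t|\leq t_*$ we thus have
  \begin{equation*}
    -t_*+u_{-t_*}\leq t+u_t\leq t_*+u_{t_*},
  \end{equation*}
  and hence $|v_t|\leq C\sup|u_t|\leq Ct_*$. Altogether $\Theta\leq C(\Theta^2+|\eps|^{1/2})$. For small $\delta$ the quadratic term can be absorbed, so that $\Theta\leq C|\eps|^{1/2}$. The second inequality in~\eqref{eq:reduced} now gives $|\eps|\leq C|\eps|^{3/2}$, which is false for small $\eps\neq0$.
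\end{proof}

\end{document}
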